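\documentclass[a4paper,10pt]{report}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ot}{\otimes}
\newcommand{\lpow}{[\![}
\newcommand{\rpow}{]\!]}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\im}{image}
\DeclareMathOperator{\coker}{coker}

\title{\bf The Morava $E$-theories of extraspecial $p$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Morava $E$-theory of the classifying space of an extraspecial $p$-group is free and lies in
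even degrees, for every prime, every height and every order. The same follows for all finite $p$-groups with
commutator subgroup of order $p$, so these groups have no odd-degree Morava $K$-theory. The proof follows the
action of the centre on $E$-theory. Using level structures and the generalised characters of Hopkins, Kuhn and
Ravenel, we decompose this action into explicit pieces, one for each isotropic subspace of the commutator form.
\end{abstract}

\tableofcontents

\chapter{Introduction}

\section{Project overview}

\subsection{Background}

Fix a prime $p$ and a height $n\geq 1$, and let $E$ and $K(n)$ be the associated Morava theories. For a finite
group $G$, the character theory of Hopkins, Kuhn and Ravenel (\cite{HKR}) describes $E^*(BG)$ rationally, but it
does not see torsion. We will call $G$ \emph{even} if $E^*(BG)$ is free over $E^*$ and concentrated in even
degrees. This is equivalent to the vanishing of $K(n)^*(BG)$ in odd degrees, and when it holds the characters
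detect all of $E^*(BG)$.

Abelian and symmetric groups are even (\cite{HKR}), as are the finite general linear groups in characteristic
other than $p$ (\cite{Tanabe}). It was once conjectured that all finite groups are even. However, Kriz
(\cite{Kriz}) and Kriz and Lee (\cite{KrizLee}) showed that a Sylow $p$-subgroup of $GL_4(\Fp)$ is not, for $p$
odd and $n\geq 2$. The question therefore has to be decided family by family; see \cite{SchusterBook} for a
survey.

The extraspecial groups are a basic test case. They are central extensions of elementary abelian groups by a
group of order $p$, and one of them has index $p$ in the example of Kriz and Lee. Their mod $p$ cohomology was
found by Quillen for $p=2$ (\cite{Quillen}) and is a long-standing problem for odd $p$ (see
\cite{BensonCarlson}). Tezuka and Yagita (\cite{TezukaYagita}) proved that those of order $p^3$ are even.
Schuster and Yagita (\cite{SchusterYagita}) treated some small extraspecial $2$-groups, and Schuster
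(\cite{Schuster32}) all groups of order $32$. Brunetti (\cite{Brunetti}) computed the $K(n)$-Euler
characteristic for every order. To the best of our knowledge evenness has remained open in general, and for odd
$p$ and arbitrary height it was open already in order $p^5$. We prove that \emph{every finite $p$-group with
commutator subgroup of order $p$, and in particular every extraspecial group, is even at all heights}.

Our method comes from Marsh's study of $E^0(BGL_p(\mathbb{F}_q))$ in \cite[Chapter 6]{Marsh}. He filters the
$E$-theory of a wreath product by powers of a class pulled back from the quotient group. Over the ring carrying
a point $w$ of order $p$ of the formal group, he uses the norm $\prod_k(x+_F[k](w))$ as a coordinate on the
quotient formal group and writes the $p^v$-series in terms of it. He then reaches integral conclusions by
matching a calculation modulo the maximal ideal against ranks supplied by character theory. We carry out this
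procedure with points spanning subgroups of every rank, and find a form of the conclusion that can be fed back
into the procedure.

We also use Kriz's observation (\cite{Kriz}) that evenness of an extension by $C_p$ is governed by a first
cohomology group. Level structures are due to Drinfeld (\cite{Drinfeld}), and the idea of stratifying $E^0(BG)$
by them is due to Greenlees and Strickland (\cite{GreenleesStrickland}).

\subsection{Outline}

Chapter 2 collects some linear algebra and the facts we need about $E$-theory. In Chapter 3 we construct
extraspecial groups $P_m$ of order $p^{2m+1}$ by the rule $P_{m+1}=(P_m\times C_p)\rtimes C_p$ and count the
isotropic subspaces of their commutator forms.

Chapter 4 is algebraic. We consider representations of the $p$-torsion subgroup scheme $H$ of the formal group
of $E$. For $0\leq j\leq n$ there is a \emph{standard lattice} $\Delta_j$, consisting of the functions on the
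quotient of $H$ by the universal level structure of rank $j$. We show that these behave like permutation modules
for a finite group, in that homomorphisms between them lift from the residue field. This gives a criterion for
a lattice to be a sum of standard ones (Theorem \ref{recognition}).

In Chapter 5 we use generalised characters to identify the rational representations of $H$ that arise from the
groups $P_m$, where $H$ acts through the centre.

Chapter 6 contains the main results. We show by induction on $m$ that $P_m$ is even and that
$$E^0(BP_m)\simeq\bigoplus_U\Delta_{\dim U},$$
where $U$ runs over the isotropic subspaces of $\Fp^{2m}$ of dimension at most $n$ (Theorem \ref{main}). From
this we deduce evenness, with a formula for the rank, for all $p$-groups with commutator subgroup of order $p$
(Theorem \ref{general}).

\section{Notational conventions}

\begin{itemize}
\item We have $E^*=E^0[u,u^{-1}]$ with $E^0=\Zp\lpow u_1,\ldots,u_{n-1}\rpow$ and $|u|=-2$. We fix a coordinate
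$x\in E^0(\mathbb{C}P^\infty)$ with formal group law $F$, and put $\langle p\rangle(x)=[p](x)/x$.
\item Tensor products without a subscript are over $E^0$.
\item We let $Q$ be an algebraic closure of the field of fractions of $E^0$.
\item We identify $C_p$ with $\mathbb{Z}/p$ and with the subgroup of order $p$ in $S^1$.
\item The centre and the commutator subgroup of $G$ are written $Z(G)$ and $G'$.
\item If a generator $\sigma$ of $C_p$ acts on $N$, then
$\widehat{H}^0(C_p;N)=N^\sigma/(1+\sigma+\ldots+\sigma^{p-1})N$.
\item Filtrations are finite, except for the one coming from a spectral sequence in Proposition \ref{extension}.
\end{itemize}

\chapter{Preliminaries}

\section{Kernels and base change}

\begin{lem}\label{base change}
Let $S$ be a Noetherian local subring of $Q$ with residue field $\Fp$, and let $f$ be a map of finitely
generated free $S$-modules. Then
$$\dim_{\Fp}\ker(\Fp\ot_S f)\geq\dim_Q\ker(Q\ot_S f),$$
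with equality if and only if $\coker(f)$ is free. In that case $\ker(f)$ is free and
$S'\ot_S\ker(f)=\ker(S'\ot_S f)$ for every $S$-algebra $S'$.
\end{lem}
\begin{proof}
Put $C=\coker(f)$. The difference between the two sides is $\dim(\Fp\ot_S C)-\dim(Q\ot_S C)$. This is the rank
of the kernel of a minimal surjection from a free module onto $C$. That kernel is torsion-free, so it has rank
zero precisely when it vanishes, that is, when $C$ is free. If $C$ is free then the image and the kernel of $f$
are summands, and the last claim follows.
\end{proof}

\section{The $E$-theory of classifying spaces}

\begin{prop}\label{facts}
Let $G$ be a finite group.
\begin{enumerate}
\item $E^*(BG)$ is finitely generated over $E^*$, and $E^0(BG)$ is a complete local ring.
\item $E^*(B(G\times C_p))=E^*(BG)\ot E^0\lpow x\rpow/[p](x)$.
\item $G$ is even if and only if $K(n)^*(BG)$ lies in even degrees. The dimension of $K(n)^*(BG)$ over $K(n)^*$
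is then the rank of $E^0(BG)$.
\end{enumerate}
\end{prop}
\begin{proof}
See \cite[Corollary 4.4]{GreenleesStrickland}, \cite[Section 5]{HKR} and \cite[Section 3]{StricklandSym}. These
results are also collected in \cite[Chapter 4]{Marsh}.
\end{proof}

Next we record what the argument of Kriz gives in $E$-theory. Write $D_1=E^0\lpow y\rpow/\langle p\rangle(y)$.
This is free over $E^0$, and $D_1/y=E^0/p$.

\begin{prop}\label{extension}
Let $\pi:G\to C_p$ be a surjection of finite groups whose kernel $G_0$ is even, and let $\sigma$ be the action
of a generator of $C_p$ on $N=E^0(BG_0)$. Suppose that $H^1(C_p;N)=0$ and that $\widehat{H}^0(C_p;N)$ is free
over $E^0/p$. Put $y=\pi^*(x)$ and $\Phi=yE^0(BG)$. Then
\begin{enumerate}
\item $E^1(BG)=0$, and restriction gives an exact sequence $0\to\Phi\to E^0(BG)\to N^\sigma\to 0$;
\item multiplication by $y$, as a map $N^\sigma=E^0(BG)/\Phi\to\Phi/y\Phi$, induces an isomorphism
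$\widehat{H}^0(C_p;N)\simeq\Phi/y\Phi$;
\item $\Phi$ is a finitely generated free $D_1$-module.
\end{enumerate}
\end{prop}
\begin{proof}
By periodicity, the spectral sequence $H^s(C_p;E^t(BG_0))\Rightarrow E^{s+t}(BG)$ vanishes unless both $s$ and
$t$ are even. It therefore collapses and converges strongly. Thus $E^1(BG)=0$, and $E^0(BG)$ has a complete
Hausdorff filtration $\mathcal{F}^0\supseteq\mathcal{F}^2\supseteq\ldots$ with
$\mathcal{F}^{2s}/\mathcal{F}^{2s+2}\simeq H^{2s}(C_p;N)$.

The class $y$ is detected by $u$ times a generator of $H^2(C_p;\mathbb{Z})$. Hence multiplication by $y$ induces
the projection $N^\sigma\to\widehat{H}^0(C_p;N)$ on the quotient with $s=0$, and an isomorphism from each later
quotient to the next. It follows that $\mathcal{F}^{2s}=y^sE^0(BG)$ and that $y$ acts injectively on
$\mathcal{F}^2=\Phi$. This proves parts 1 and 2.

Since $[p](y)=0$, the ideal $\Phi$ is a $D_1$-module, and it is finitely generated by Proposition \ref{facts}.
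Lifting a basis of $\Phi/y\Phi$ over $D_1/y$ gives a surjection from a free $D_1$-module onto $\Phi$. As $y$ is
regular on $\Phi$, the kernel is zero modulo $y$, and so is zero by Nakayama's lemma.
\end{proof}

\begin{lem}\label{central}
Let $W$ be a finite $p$-group and $C$ a central subgroup with $C\cap W'=1$. Then $E^*(BW)$ is isomorphic, as a
graded $E^*$-module, to the sum of $|C|^n$ copies of $E^*(B(W/C))$. In particular $W$ is even if and only if
$W/C$ is.
\end{lem}
\begin{proof}
By induction we may assume that $|C|=p$. Put $G=W/C$. As $C$ embeds in $W/W'$, there is a character
$\chi:W\to S^1$ which is injective on $C$, and $\chi^p$ descends to a character $\lambda$ of $G$. Then $W$ is the
kernel of the surjection $G\times S^1\to S^1$, $(g,\zeta)\mapsto\zeta^p\lambda(g)^{-1}$. So $BW$ is a circle
bundle over $BG\times\mathbb{C}P^\infty$, with Euler class $[p](x)-_F\lambda^*(x)$.

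This class is a Weierstrass series of degree $p^n$ over the complete local ring $E^0(BG)$. By Weierstrass
division, multiplication by it on $E^0(BG)\lpow x\rpow$ is split injective over $E^0(BG)$, with free cokernel of
rank $p^n$. Tensoring with the finitely generated modules $E^i(BG)$ and using the Gysin sequence gives the first
claim. The second follows because $E^0$ is local.
\end{proof}

\chapter{The structure of the extraspecial groups}

\section{The groups $P_m$}

Let $P_0=Z=\langle z\rangle$ be a copy of $C_p$. Given $P_m$, with $Z$ as a central subgroup, put
$$P_{m+1}=(P_m\times\langle\xi\rangle)\rtimes\langle\eta\rangle,\qquad
\eta(g,\xi^i)\eta^{-1}=(gz^i,\xi^i),$$
where $\xi$ and $\eta$ have order $p$. For $m\geq 1$ the group $P_m$ is the extraspecial group $p^{1+2m}_+$. The
quotient $V_m=P_m/Z$ is an $\Fp$-vector space of dimension $2m$, and the commutator defines a non-degenerate
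alternating form $\beta$ on it. We write $\pi:P_{m+1}\to\langle\eta\rangle=C_p$ for the projection, and also for
the induced linear form on $V_{m+1}$. The kernel of this form is $V_m\oplus\langle\xi\rangle=\xi^\perp$.

\begin{defn}
Let $I(m,j)$ be the number of isotropic subspaces of $V_m$ of dimension $j$. Let $I'(m+1,j)$ be the number of
isotropic subspaces of $V_{m+1}$ of dimension $j$ on which $\pi$ is non-zero.
\end{defn}

\begin{lem}\label{count}
We have $I(m,j)=\prod_{i=0}^{j-1}(p^{2m-2i}-1)/(p^{i+1}-1)$. For $j\geq 1$,
\begin{align*}
I'(m+1,j)&=p^jI(m,j-1)+p^j(p^j-1)I(m,j),\\
I(m+1,j)&=I'(m+1,j)+p^jI(m,j)+I(m,j-1).
\end{align*}
\end{lem}
\begin{proof}
Counting pairs $U_0\subset U$ of isotropic subspaces of dimensions $j-1$ and $j$ gives
$$(p^j-1)I(m,j)=(p^{2m-2j+2}-1)I(m,j-1),$$
and hence the product formula.

Now count pairs $(U,v)$ with $U\leqslant V_{m+1}$ isotropic of dimension $j$, $v\in U$ and $\pi(v)=1$. There are
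$p^{2m+1}$ choices for $v$. Then $U=\langle v\rangle\oplus U_0$, where $U_0=U\cap\xi^\perp$ is any isotropic
subspace of dimension $j-1$ in the non-degenerate space $\langle\xi,v\rangle^\perp\simeq V_m$. Each $U$ occurs
$p^{j-1}$ times, so $I'(m+1,j)=p^{2m+2-j}I(m,j-1)$. By the displayed identity this agrees with the stated
formula.

Finally, an isotropic subspace of $V_m\oplus\langle\xi\rangle$ is either the graph of a linear form on an
isotropic subspace of $V_m$, or the sum of such a subspace with $\langle\xi\rangle$. This gives the last
formula.
\end{proof}

\section{Groups with commutator subgroup of order $p$}

The next lemma is a form of the standard fact that these groups are isoclinic to the $P_m$.

\begin{lem}\label{isoclinic}
Let $G$ be a finite $p$-group with $|G'|=p$. Then $[G:Z(G)]=p^{2m}$ for some $m\geq 1$. Further, there is a
finite $p$-group $W$ with central subgroups $A$ and $B$, of orders $p$ and $|Z(G)|$, such that
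$$A\cap W'=B\cap W'=1,\qquad W/A\simeq G,\qquad W/B\simeq P_m.$$
\end{lem}
\begin{proof}
The subgroup $G'$ is central, being normal of order $p$. Hence the commutator is bilinear and $p$-th powers are
central. After identifying $G'$ with $Z$, the quotient $G/Z(G)$ is therefore an $\Fp$-vector space with a
non-degenerate alternating form, and we choose an isometry with some $V_m$. Put $W=G\times_{V_m}P_m$. Then $W'$
is the diagonal in $G'\times Z$, and we take $A=1\times Z$ and $B=Z(G)\times 1$.
\end{proof}

\chapter{Level structures and standard lattices}

\section{Level structures}

Let $S$ be a complete local Noetherian $E^0$-algebra with maximal ideal $\mathfrak{m}$. A \emph{level structure
of rank $j$} over $S$ is a homomorphism $\phi:\Fp^j\to(\mathfrak{m},+_F)$ such that the series
$$g_j(x)=\prod_{\alpha\in\Fp^j}(x-_F\phi(\alpha))$$
divides $[p](x)$. We write $r_j(x)=[p](x)/g_j(x)$, and $\epsilon_1,\ldots,\epsilon_j$ for the standard basis of
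$\Fp^j$.

\begin{prop}[Drinfeld, Lubin]\label{level}
Let $0\leq j\leq n$.
\begin{enumerate}
\item There is a universal level structure $\phi$ of rank $j$. It is defined over a regular local ring $D_j$
which is finite and free over $E^0$. We have $D_0=E^0$ and, for $j<n$,
$$D_{j+1}=D_j\lpow a\rpow/r_j(a),\qquad a=\phi(\epsilon_{j+1}).$$
\item There is a formal group law $F_j$ over $D_j$ for which $g_j$ is a homomorphism $F\to F_j$, and there is a
homomorphism $\psi_j:F_j\to F$ with $[p](x)=\psi_j(g_j(x))$.
\end{enumerate}
\end{prop}
\begin{proof}
Part 1 is contained in \cite[Proposition 4.3]{Drinfeld} and its proof, and part 2 is the quotient construction
of \cite{Lubin}. Both are also treated in \cite{FSFG}.
\end{proof}

The series $g_j$, $r_j$ and $\psi_j$ have Weierstrass degrees $p^j$, $p^n-p^j$ and $p^{n-j}$. In particular $r_n$
is a unit, and we put $D_j=0$ for $j>n$. We write $y=\phi(\epsilon_1)$, which agrees with our earlier description
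of $D_1$. Comparing linear terms in part 2 gives
\begin{equation}\label{p=be}
p=b_je_j,\qquad\text{where}\quad b_j=\psi_j'(0),\quad e_j=\prod_{\alpha\neq 0}\phi(\alpha).
\end{equation}
Thus $\phi(\alpha)$ is a non-zero element of the domain $D_j$ whenever $\alpha\neq 0$. Since
$r_j=\psi_j(g_j)/g_j$, we also have
\begin{equation}\label{r=b}
r_j(x)=b_j\mod g_j(x).
\end{equation}

\section{The standard lattices}

Let $\cO=E^0\lpow x\rpow/[p](x)$, the Hopf algebra of the finite flat commutative group scheme $H$, and let
$\cH=\Hom_{E^0}(\cO,E^0)$ be the dual algebra. This is commutative, and an $\cO$-comodule is the same thing as
an $\cH$-module. For an $E^0$-algebra $S$ put $\cH_S=S\ot\cH$. A \emph{lattice over $S$} is an $\cH_S$-module
which is finitely generated and free over $S$.

Evaluation at a point $a\in H(S)$ is an element $\tau_a\in\cH_S$ with $\tau_a^p=1$. The group $\Theta=H(Q)$ is
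isomorphic to $\Fp^n$, and $\cH_Q$ is its group algebra, which is semisimple.

\begin{defn}
For $0\leq j\leq n$ let $\Delta_j=D_j\lpow t\rpow/\psi_j(t)$, with the $D_j$-linear coaction
$$f(t)\mapsto f(t+_{F_j}g_j(x))\in\Delta_j\ot\cO.$$
This is free of rank $p^{n-j}$ over $D_j$. The \emph{standard lattices over $D_l$} are the $\Delta_j$ with
$l\leq j\leq n$, regarded as lattices over the subring $D_l$ of $D_j$. We put $\Delta_j=0$ for $j>n$.
\end{defn}

\begin{lem}\label{symmetry}
Let $D_l$ act on $\Delta_j$ through the map $D_l\to D_j$ induced by any injection $\Fp^l\to\Fp^j$. The resulting
lattice over $D_l$ is isomorphic to the standard one. In particular
$\Delta_j/\phi(\alpha)\simeq\Delta_j/y$ as $\cH$-modules for each $\alpha\neq 0$.
\end{lem}
\begin{proof}
The group $GL_j(\Fp)$ acts on the $E^0$-algebra $D_j$. It fixes $g_j$, and hence $F_j$ and $\psi_j$. It therefore
acts on $\Delta_j$ by $\cH$-linear maps which are semilinear over $D_j$. It remains to note that it is transitive
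on the injections $\Fp^l\to\Fp^j$.
\end{proof}

\section{Difference operators}

We first describe translation by a point which extends the level structure.

\begin{lem}\label{difference}
Let $j<n$, and put $a=\phi(\epsilon_{j+1})$, $w=g_j(a)\in D_{j+1}$ and $X=D_{j+1}\ot_{D_j}\Delta_j$. Then
$\Delta_{j+1}$ embeds in $X$ as an $\cH_{D_{j+1}}$-submodule and a $D_{j+1}$-summand. There are
$\cH_{D_{j+1}}$-linear endomorphisms $\nabla$ and $\nu$ of $X$ with
$$\tau_a-1=w\nabla,\qquad 1+\tau_a+\ldots+\tau_a^{p-1}=w^{p-1}\nu,$$
and they satisfy $\ker(\nabla)=\im(\nu)=\Delta_{j+1}$ and $\ker(\nu)=\im(\nabla)$. In particular
$\coker(\nabla)\simeq\Delta_{j+1}$.
\end{lem}
\begin{proof}
Put $\gamma(t)=\prod_{i=0}^{p-1}(t-_{F_j}[i]_{F_j}(w))$. Then $g_{j+1}=\gamma\circ g_j$. It follows that
$\gamma$ is a homomorphism $F_j\to F_{j+1}$ and that $\psi_j=\psi_{j+1}\circ\gamma$. So $t\mapsto\gamma(t)$
defines an $\cH$-linear map of $D_{j+1}$-algebras $\Delta_{j+1}\to X$. As $\gamma(t)=t^p$ modulo the maximal
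ideal of $D_{j+1}$, the ring $X$ is free over $\Delta_{j+1}$ on $1,t,\ldots,t^{p-1}$.

The ring automorphism $\tau_a$ sends $t$ to $t+_{F_j}w$ and fixes $\gamma(t)$. For any series $f$, the difference
$f(t+_{F_j}w)-f(t)$ is divisible by $w$. Also $w$ is regular on $X$, being a non-zero element of $D_{j+1}$. Thus
$\nabla=(\tau_a-1)/w$ is well defined, and it is linear over both $\cH$ and $\Delta_{j+1}$.

Modulo the maximal ideal of $\Delta_{j+1}$, the ring $X$ becomes $\Fp[t]/t^p$. There $\nabla$ becomes
$\lambda(t)\,d/dt$, where $\lambda(t)$ is the coefficient of $s$ in $t+_{F_j}s$, so that $\lambda(0)=1$. Hence,
for $0\leq i<p$, the element $\nabla^i(t^{p-1})$ reduces to a non-zero multiple of $t^{p-1-i}$ plus higher terms.
These $p$ elements therefore form a basis of $X$ over $\Delta_{j+1}$. In other words
$$X\simeq\Delta_{j+1}[T]/\chi(T)$$
as a $\Delta_{j+1}[T]$-module, where $T$ acts as $\nabla$ and $\chi$ is monic of degree $p$.

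From $\tau_a^p=1$ we get $(1+wT)^p-1=w^p\chi(T)$. Hence $\chi(T)=T\chi_0(T)$, where $\chi_0$ is monic and
$w^{p-1}\chi_0(T)=\sum_{i<p}(1+wT)^i$. Put $\nu=\chi_0(\nabla)$, which is $\cH$-linear because $w^{p-1}\nu$ is.
Both $T$ and $\chi_0(T)$ are regular in $\Delta_{j+1}[T]$, so $\ker(\nabla)=\im(\nu)$ and
$\ker(\nu)=\im(\nabla)$. Finally, $\im(\nu)$ is a cyclic $\Delta_{j+1}$-module containing the basis element $1$
of $X$. Since $\Delta_{j+1}$ is local, it equals $\Delta_{j+1}\cdot 1$.
\end{proof}

We now allow the point $a$ to lie in the span of the given level structure as well.

\begin{lem}\label{degenerate}
Let $0\leq j\leq n$ and $\Sigma\subseteq\Fp^j$. Put $c=\prod_{\alpha\in\Sigma}(a-_F\phi(\alpha))\in
D_j\lpow a\rpow$ and $N=\Delta_j\lpow a\rpow/(c\,r_j(a))$. Then $N$ has an endomorphism $\partial$, linear over
$\cH$ and $D_j\lpow a\rpow$, with the following properties.
\begin{enumerate}
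\item $\tau_a-1=(g_j(a)/c)\,\partial$.
\item The kernel of $\partial$ is the preimage of $\Delta_{j+1}\subseteq N/r_j(a)$.
\item There are exact sequences
$$0\to N/c\to\ker(\partial)\to\Delta_{j+1}\to 0,\qquad 0\to\Delta_{j+1}\to\coker(\partial)\to N/c\to 0.$$
\item The module $N/c$ has a filtration with one quotient for each $\alpha\in\Sigma$, namely $\Delta_j$ with $a$
acting as $\phi(\alpha)$.
\end{enumerate}
\end{lem}
\begin{proof}
The module $N/r_j(a)$ is the module $X$ of Lemma \ref{difference} if $j<n$, and is zero if $j=n$. Since
$\Delta_j\lpow a\rpow$ is free over the domain $D_j\lpow a\rpow$, multiplication by $c$ gives an isomorphism
$N/r_j(a)\simeq cN$. In the same way $N/c\simeq r_j(a)N$. Define $\partial$ to be the composite
$$N\longrightarrow N/r_j(a)\overset{\nabla}{\longrightarrow}N/r_j(a)\overset{c}{\longrightarrow}N.$$
For $f\in D_j\lpow a,t\rpow$, write $f(t+_{F_j}g_j(a))-f(t)=g_j(a)f_1$. Then $f_1$ represents $\nabla f$, so
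$\partial f=cf_1$, which proves part 1. Parts 2 and 3 follow from Lemma \ref{difference}, because the first map
in the composite is onto with kernel $N/c$ and the last is injective with cokernel $N/c$. For part 4, filter by
partial products of the factors of $c$.
\end{proof}

\section{Recognising sums of standard lattices}

In this section $S$ is either $D_0$ or $D_1$, with a chosen $E^0$-algebra embedding in $Q$. For a lattice $M$
over $S$ we write $\overline{M}=\Fp\ot_S M$ and $M_Q=Q\ot_S M$. Our aim is the following criterion.

\begin{theorem}\label{recognition}
Let $M$ be a lattice over $S$ and let $\Delta=\Delta^{(1)}\oplus\ldots\oplus\Delta^{(d)}$ be a sum of standard
lattices over $S$. Suppose that $M_Q\simeq\Delta_Q$ as $\cH_Q$-modules, and that $\overline{M}$ has a filtration
by $\cH$-submodules with quotients $\overline{\Delta}{}^{(1)},\ldots,\overline{\Delta}{}^{(d)}$. Then
$M\simeq\Delta$.
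\end{theorem}

The proof requires us to understand homomorphisms between standard lattices, so we begin with a presentation
of them.

\begin{lem}\label{cyclic}
For $0\leq l\leq n$ there are quotient rings $R_l=\cH_{D_l}/J_l$, with $J_0=0$, such that $\Delta_l\simeq R_l$ as
$\cH_{D_l}$-modules. For $l<n$ we have $R_{l+1}=(D_{l+1}\ot_{D_l}R_l)/\delta_l$, where $\delta_l$ satisfies
$g_l(a)\delta_l=\tau_a-1$ for $a=\phi(\epsilon_{l+1})$.
\end{lem}
\begin{proof}
A finite-dimensional Hopf algebra over a field is free of rank one over its dual (\cite{LarsonSweedler}).
Applying this to $\Fp\ot\cO$ and lifting a generator shows that $\Delta_0=\cO$ is free of rank one over $\cH$.
Suppose that $\Delta_l\simeq R_l$. Then the operator $\nabla$ of Lemma \ref{difference} is a module endomorphism
of the commutative ring $D_{l+1}\ot_{D_l}R_l$, so it is multiplication by some element $\delta_l$. Its cokernel
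is $\Delta_{l+1}$.
\end{proof}

\begin{prop}\label{rigid}
For standard lattices $\Delta_i$ and $\Delta_j$ over $S$ we have
$$\dim_{\Fp}\Hom_{\cH_{\Fp}}(\overline{\Delta}_i,\overline{\Delta}_j)=
\dim_Q\Hom_{\cH_Q}((\Delta_i)_Q,(\Delta_j)_Q).$$
\end{prop}
\begin{proof}
Write $S=D_s$. For an $\cH_S$-module $M$ and $s\leq l\leq n$, let $T_l(M)$ be the submodule of $D_l\ot_S M$
annihilated by $J_l$. The ring $D_l$ is obtained from $S$ by successively adjoining roots of monic polynomials,
so $\Hom_S(D_l,S)\simeq D_l$ as $D_l$-modules. Thus Lemma \ref{cyclic} gives a natural isomorphism
\begin{equation}\label{adjunction}
\Hom_{\cH_S}(\Delta_l,M)=\Hom_{\cH_{D_l}}(\Delta_l,\Hom_S(D_l,M))\simeq T_l(M).
\end{equation}
Since $D_{l+1}$ is free over $D_l$, the same lemma gives
\begin{equation}\label{recursion}
T_{l+1}(M)=\ker\big(\delta_l\text{ acting on }D_{l+1}\ot_{D_l}T_l(M)\big).
\end{equation}
We claim that, for $s\leq l\leq n$,
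\begin{enumerate}
\item[(a)] $T_l(\Delta_j)$ has a filtration whose quotients are standard lattices over $D_l$, and
\item[(b)] $S'\ot_S T_l(\Delta_j)=T_l(S'\ot_S\Delta_j)$ for every $S$-algebra $S'$.
\end{enumerate}
Granted this, (\ref{adjunction}) shows that both dimensions in the statement equal the rank of the free
$S$-module $T_i(\Delta_j)$.

For $l=s$ it is enough to see that $J_s$ annihilates $\Delta_j$. If $s=0$ then $J_s=0$. If $s=1$ then $J_s$ is
generated by $\delta_0$, and $y\delta_0=\tau_y-1$ acts as zero because $g_j(y)=0$. As $y$ is regular on
$\Delta_j$, so does $\delta_0$.

Suppose that the claim holds for some $l<n$, and consider one quotient $\Delta_k$ in (a). Put
$c=g_k(a)/g_l(a)$, which corresponds to the subset $\Sigma=\Fp^k\setminus\Fp^l$. Then $r_l(a)=c\,r_k(a)$, so
$D_{l+1}\ot_{D_l}\Delta_k$ is the module $N$ of Lemma \ref{degenerate}. On it we have
$g_l(a)\delta_l=\tau_a-1=g_l(a)\partial$. Since $N$ is free over $D_{l+1}$, this gives $\delta_l=\partial$. By
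Lemma \ref{degenerate}, the kernel and cokernel of $\delta_l$ on $N$ are filtered by copies of $\Delta_k$ and
$\Delta_{k+1}$. The ring $D_{l+1}$ acts on these through the injections which are standard on $\Fp^l$ and send
$\epsilon_{l+1}$ to an element of $\Sigma$, or to $\epsilon_{k+1}$. By Lemma \ref{symmetry} they are standard
lattices over $D_{l+1}$, and in particular are free over $S$.

We now apply the snake lemma to $\delta_l$ at successive stages of the filtration of
$D_{l+1}\ot_{D_l}T_l(\Delta_j)$. After tensoring over $S$ with $Q$, the element $g_l(a)$ is invertible and
$\tau_a$ acts semisimply, so the connecting maps become zero. Inductively their targets are free over $S$, so
they are zero already. Hence the kernel and cokernel of $\delta_l$ on the whole module are filtered by standard
lattices over $D_{l+1}$. By (\ref{recursion}) this proves (a) for $l+1$. As the cokernel is free over $S$, Lemma
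\ref{base change} and (\ref{recursion}) give (b) for $l+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{recognition}]
The module $\Hom_{\cH_S}(\Delta,M)$ is the kernel of a map
$$f:\Hom_S(\Delta,M)\to\Hom_S(\cH\ot\Delta,M)$$
of free $S$-modules, and the kernels of $\Fp\ot_S f$ and $Q\ot_S f$ are the corresponding spaces of homomorphisms
over $\Fp$ and $Q$. Writing $\Hom$ for equivariant homomorphisms, we get
\begin{align*}
\dim\Hom(\overline{\Delta},\overline{M})&\leq\textstyle\sum_i\dim\Hom(\overline{\Delta},\overline{\Delta}{}^{(i)})
&&\text{by left exactness}\\
&=\dim\Hom(\Delta_Q,\Delta_Q)&&\text{by Proposition \ref{rigid}}\\
&=\dim\Hom(\Delta_Q,M_Q)&&\text{by hypothesis}\\
&\leq\dim\Hom(\overline{\Delta},\overline{M})&&\text{by Lemma \ref{base change}.}
\end{align*}
Both inequalities are therefore equalities. The first equality says that $\Hom(\overline{\Delta},-)$ is exact
at each stage of the filtration of $\overline{M}$. Each $\overline{\Delta}{}^{(i)}$ is a summand of
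$\overline{\Delta}$, so each stage splits and there is an isomorphism $\overline{\Delta}\to\overline{M}$. By the
second equality and Lemma \ref{base change}, this lifts to a map of lattices $\Delta\to M$. The lift is an
isomorphism since $S$ is local and both modules are free.
\end{proof}

\begin{cor}\label{split}
A lattice over $S$ which has a filtration with standard quotients is isomorphic to the sum of those quotients.
\end{cor}
\begin{proof}
The filtration splits over $S$, so it induces one on $\overline{M}$ with the expected quotients. The filtration
of $M_Q$ splits because $\cH_Q$ is semisimple. Now apply Theorem \ref{recognition}.
\end{proof}

\section{Translation by the universal point}

For an $\cH$-module $M$ put $N(M)=M\ot E^0\lpow a\rpow/[p](a)$, with $\cH$ acting on the first factor. We let a
generator $\sigma$ of $C_p$ act on $N(M)$ as $\tau_a$. The two actions commute, and the construction is additive
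in $M$.

\begin{prop}\label{Tate}
Let $0\leq j\leq n$ and $N=N(\Delta_j)$. Then $H^1(C_p;N)=0$. Further, as $\cH$-modules,
\begin{enumerate}
\item $N^\sigma$ is filtered by $p^j$ copies of $\Delta_j$ and one copy of $\Delta_{j+1}$;
\item $\widehat{H}^0(C_p;N)$ is filtered by $p^j(p^j-1)$ copies of $\Delta_j/y$ and $p^{j+1}$ copies of
$\Delta_{j+1}/y$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $g=g_j(a)$ and $r=r_j(a)$. We apply Lemma \ref{degenerate} with $\Sigma=\Fp^j$, so that $c=g$ and
$\partial=\sigma-1$. This gives part 1 and shows that $\coker(\sigma-1)$ is free over $E^0$. The group
$H^1(C_p;N)$ is a submodule of this cokernel and is killed by $p$, so it is zero.

For part 2 we use the notation of Lemma \ref{difference}; when $j=n$ the terms involving $X$ or $\Delta_{j+1}$
are zero. Put $Y=N/g$. This is a sum of $p^j$ copies of $\Delta_j$ on which $\sigma$ acts trivially, so
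$\widehat{H}^{-1}(C_p;Y)=0$. Since $gN\simeq N/r=X$, we get an exact sequence
$$0\to\widehat{H}^0(C_p;X)\to\widehat{H}^0(C_p;N)\to Y/pY.$$
By Lemma \ref{difference} the first term is $\Delta_{j+1}/w^{p-1}$.

Let $Y_1$ be the image of $N^\sigma$ in $Y$. As $N^\sigma$ is the preimage of $\Delta_{j+1}\subseteq N/r$, the
module $Y_1$ contains $rY$, and $Y_1/rY$ is the image of $\Delta_{j+1}$ in $N/(g,r)=X/w$. This image is
$\Delta_{j+1}/w$, because $\Delta_{j+1}$ is a $D_{j+1}$-summand of $X$. By (\ref{p=be}) and (\ref{r=b}) we have
$rY=b_jY\supseteq pY$ and $rY/pY\simeq Y/e_j$. The image of the last map in the exact sequence is $Y_1/pY$.
Thus $\widehat{H}^0(C_p;N)$ has a filtration with quotients
$$\Delta_{j+1}/w^{p-1},\qquad(\Delta_j/e_j)^{\oplus p^j},\qquad\Delta_{j+1}/w.$$
Now $w=\prod_{\alpha\in\Fp^j}\phi(\epsilon_{j+1}-\alpha)$ is a product of $p^j$ non-zero values of $\phi$, and
$e_j$ is a product of $p^j-1$ of them. Filtering by partial products and applying Lemma \ref{symmetry} gives
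$p^j(p^j-1)$ copies of $\Delta_j/y$ and $(p-1)p^j+p^j$ copies of $\Delta_{j+1}/y$.
\end{proof}

\chapter{Generalised character theory}

\section{Generalised characters and the centre}

Put $\Lambda=\Zp^n$. For a finite group $G$, let $\Rep(\Lambda,G)$ be the set of conjugacy classes of continuous
homomorphisms $\Lambda\to G$.

\begin{prop}[Hopkins, Kuhn, Ravenel]\label{HKR}
There is an isomorphism of $Q$-algebras $Q\ot E^0(BG)\simeq\Map(\Rep(\Lambda,G),Q)$, natural in the finite group
$G$.
\end{prop}
\begin{proof}
This follows from \cite[Theorem C]{HKR} by extending scalars to $Q$.
\end{proof}

Taking $G=C_p$ identifies $\Theta=H(Q)$ with $\Hom(\Lambda,C_p)$.

Suppose that $G$ contains $Z=C_p$ as a central subgroup. Multiplication is then a homomorphism
$\mu:G\times Z\to G$, and $\mu^*:E^0(BG)\to E^0(BG)\ot\cO$ makes $E^0(BG)$ into an $\cH$-module. By naturality,
the resulting action of $\Theta$ on $Q\ot E^0(BG)$ comes from the action of $\Hom(\Lambda,Z)$ on
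$\Rep(\Lambda,G)$ by pointwise multiplication.

\section{Applying the character theory}

Fix an $E^0$-algebra embedding $D_1\to Q$. It sends $y$ to the coordinate of a non-zero point $\theta\in\Theta$.

\begin{lem}\label{standard character}
For $j\geq 1$ there is an isomorphism of representations of $\Theta$
$$Q\ot_{D_1}\Delta_j\simeq\bigoplus_\iota\Map(\Theta/\im(\iota),Q),$$
where $\iota$ runs over the linear injections $\Fp^j\to\Theta$ with $\iota(\epsilon_1)=\theta$.
\end{lem}
\begin{proof}
Both sides are zero for $j>n$, so let $j\leq n$. The roots of $[p](x)$ in $Q$ are distinct. The description of
$D_j$ in Proposition \ref{level} therefore shows that $Q\ot_{D_1}D_j$ is a product of copies of $Q$, one for each
$\iota$. The substitution $t=g_j(x)$ embeds $\Delta_j$ equivariantly in $D_j\ot\cO$ as a $D_j$-summand. On the
factor indexed by $\iota$ this gives a subspace of $\Map(\Theta,Q)$ of dimension $p^{n-j}$, consisting of
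functions invariant under $\im(\iota)$. By dimension it contains all such functions.
\end{proof}

Now let $y=\pi^*(x)\in E^0(BP_{m+1})$ and $\Phi=yE^0(BP_{m+1})$. Since $\pi$ is trivial on $Z$ we have
$\mu^*(y)=y\ot 1$. Hence multiplication by $y$ is $\cH$-linear, and $\Phi$ is an $\cH_{D_1}$-module.

\begin{prop}\label{Phi character}
There is an isomorphism of $\cH_Q$-modules
$$Q\ot_{D_1}\Phi\simeq\bigoplus_{j=1}^n(Q\ot_{D_1}\Delta_j)^{\oplus I'(m+1,j)}.$$
\end{prop}
\begin{proof}
Under Proposition \ref{HKR}, the class $y$ is the function sending $\rho$ to the coordinate of
$\pi\rho\in\Theta$. So $Q\ot_{D_1}\Phi$ is the space of functions on those classes in $\Rep(\Lambda,P_{m+1})$ for
which $\pi\rho=\theta$.

A homomorphism $\bar\rho:\Lambda\to V_{m+1}$ lifts to $P_{m+1}$ precisely when its image $U$ is isotropic. Its
lifts are then permuted freely and transitively by $\Theta$. Conjugation by an element lying over $v\in V_{m+1}$
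multiplies each lift by $\beta(v,\bar\rho(-))\in\Theta$. As $\beta$ is non-degenerate, these elements make up the
image of the injection $\iota=\bar\rho^*:U^*\to\Theta$. The conjugacy classes lying over $\bar\rho$ thus form a
single orbit, isomorphic to $\Theta/\im(\iota)$.

For fixed $U$, the rule $\bar\rho\mapsto\iota$ is a bijection from surjections $\Lambda\to U$ to injections
$U^*\to\Theta$. The condition $\pi\rho=\theta$ becomes $\iota(\pi|_U)=\theta$, which forces $\pi|_U\neq 0$. For
each such $U$, choose a basis of $U^*$ beginning with $\pi|_U$. Lemma \ref{standard character} then identifies
the contribution of $U$ with $Q\ot_{D_1}\Delta_{\dim U}$.
\end{proof}

\chapter{The $E$-theory of the extraspecial groups}

\section{The module $E^0(BP_m)$}

We can now prove our structure theorem. Recall that $p$ is any prime and that $n\geq 1$ is arbitrary.

\begin{theorem}\label{main}
For every $m\geq 0$ the group $P_m$ is even, and there is an isomorphism of $\cH$-modules
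$$E^0(BP_m)\simeq\bigoplus_{j=0}^n\Delta_j^{\oplus I(m,j)}.$$
\end{theorem}
\begin{proof}
We use induction on $m$. The group $P_0=Z$ is even, with $E^0(BZ)=\cO=\Delta_0$. Suppose that the result holds
for $m$, and put $M=E^0(BP_m)$.

The kernel of $\pi:P_{m+1}\to C_p$ is $P_m\times\langle\xi\rangle$. By Proposition \ref{facts} it is even, and
its $E$-theory in degree zero is $N=M\ot E^0\lpow a\rpow/[p](a)$. Conjugation by $\eta$ is the map
$(g,\xi^i)\mapsto(\mu(g,z^i),\xi^i)$. On $N$ it therefore fixes $a$ and restricts to the coaction $\mu^*$ on $M$;
that is, it acts as $\tau_a$. Since $Z\leqslant P_m$, the algebra $\cH$ acts on $N$ through $M$. So $N=N(M)$, with
both of its actions, and we may apply Proposition \ref{Tate} to each summand of $M$. We find that
$H^1(C_p;N)=0$. We also find that $\widehat{H}^0(C_p;N)$ is filtered by the modules $\Delta_j/y$ for
$1\leq j\leq n$, with multiplicities
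$$p^jI(m,j-1)+p^j(p^j-1)I(m,j).$$
By Lemma \ref{count} this number is $I'(m+1,j)$.

Each $\Delta_j/y$ is free over $D_1/y=E^0/p$, so Proposition \ref{extension} applies. Thus $E^1(BP_{m+1})=0$, the
ideal $\Phi=yE^0(BP_{m+1})$ is a lattice over $D_1$, and we have
\begin{equation}\label{sequence}
0\to\Phi\to E^0(BP_{m+1})\to N^\sigma\to 0,\qquad\Phi/y\Phi\simeq\widehat{H}^0(C_p;N).
\end{equation}
These maps are $\cH$-linear, since restriction and multiplication by $y$ are.

The filtration of $\Phi/y\Phi$ has quotients which are free over $E^0/p$. It therefore induces a filtration of
$\Fp\ot_{D_1}\Phi$ in which $\Fp\ot_{D_1}\Delta_j$ occurs $I'(m+1,j)$ times. By Proposition \ref{Phi character},
the same multiplicities describe $Q\ot_{D_1}\Phi$. Theorem \ref{recognition}, with $S=D_1$, now gives
$$\Phi\simeq\bigoplus_{j=1}^n\Delta_j^{\oplus I'(m+1,j)}.$$

By part 1 of Proposition \ref{Tate}, the module $N^\sigma$ is filtered by one copy of $\Delta_0$ and
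$p^jI(m,j)+I(m,j-1)$ copies of $\Delta_j$ for each $1\leq j\leq n$. Using (\ref{sequence}) and Lemma \ref{count},
we see that $E^0(BP_{m+1})$ is filtered by standard lattices over $E^0$, with $\Delta_j$ occurring $I(m+1,j)$
times. In particular it is free over $E^0$, so $P_{m+1}$ is even. Corollary \ref{split}, with $S=D_0$, gives the
direct sum decomposition.
\end{proof}

\section{Groups with commutator subgroup of order $p$}

Every extraspecial group, of either type, has commutator subgroup of order $p$. So does its central product with
any cyclic $p$-group. All of these are covered by the next result.

\begin{theorem}\label{general}
Let $G$ be a finite $p$-group with $|G'|=p$, and write $[G:Z(G)]=p^{2m}$. Then, for every $n\geq 1$, the module
$E^*(BG)$ is concentrated in even degrees and is free over $E^*$ of rank
$$|Z(G)|^n\sum_{j=0}^{\min(m,n)}p^{-j}\prod_{i=0}^{j-1}\frac{(p^{2m-2i}-1)(p^n-p^i)}{p^{i+1}-1}.$$
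Further, $K(n)^*(BG)$ is concentrated in even degrees and has this dimension over $K(n)^*$.
\end{theorem}
\begin{proof}
Take $W$, $A$ and $B$ as in Lemma \ref{isoclinic}. The group $W/B\simeq P_m$ is even by Theorem \ref{main}. Two
applications of Lemma \ref{central} show that $W$ and $G\simeq W/A$ are even, and that the rank for $G$ is
$(|Z(G)|/p)^n$ times the rank for $P_m$. By Proposition \ref{level}, the rank of $\Delta_j$ over $E^0$ is
$p^{n-j}\prod_{i<j}(p^n-p^i)$. The formula now follows from Theorem \ref{main} and Lemma \ref{count}, and the last
statement from Proposition \ref{facts}.
\end{proof}

For the non-abelian groups of order $p^3$ the formula gives the known rank $p^{2n}+p^{2n-1}-p^{n-1}$.

\begin{cor}
Let $G$ be a finite group with a Sylow $p$-subgroup $P$ such that $|P'|\leq p$. Then
\begin{enumerate}
\item $G$ is even at every height;
\item the restriction maps from $E^*(BG)$ to the abelian $p$-subgroups of $G$ are jointly injective;
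\item the $p$-completed Brown--Peterson cohomology of $BG$ is concentrated in even degrees.
\end{enumerate}
\end{cor}
\begin{proof}
The group $P$ is even, by Theorem \ref{general} if $|P'|=p$ and by Lemma \ref{central} if $P$ is abelian. The
transfer makes $E^*(BG)$ a summand of $E^*(BP)$, which gives part 1. It follows that $E^0(BG)$ embeds in
$Q\ot E^0(BG)$. Every homomorphism $\Lambda\to G$ factors through an abelian $p$-subgroup, so part 2 follows from
Proposition \ref{HKR}. Ravenel, Wilson and Yagita (\cite{RWY}) show that a space of finite type whose Morava
$K$-theory is even at all heights has even $p$-completed Brown--Peterson cohomology, and this gives part 3.
\end{proof}

\begin{rem}
The decomposition in Theorem \ref{main} is one of $\cH$-modules, and it does not give a presentation of the ring
$E^0(BP_m)$. In particular, we do not claim that these groups are good in the sense of \cite{HKR}, which would
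require generation by transfers of Euler classes.
\end{rem}

\appendix
\chapter{Glossary}

\begin{itemize}
\item $D_j$ is the ring carrying the universal level structure $\phi$ of rank $j$.
\item $\Delta_j=D_j\lpow t\rpow/\psi_j(t)$ is the $j$-th standard lattice.
\item $g_j$ is the isogeny with kernel spanned by $\phi$, and $[p]=g_jr_j=\psi_j\circ g_j$.
\item $H$ is the $p$-torsion of the formal group, $\cO$ is its ring of functions and $\cH$ is the dual of $\cO$.
\item $I(m,j)$ counts the isotropic $j$-dimensional subspaces of $V_m$, and $I'(m+1,j)$ counts those of
$V_{m+1}$ not contained in $\ker(\pi)$.
\item $P_m$ is the group $p^{1+2m}_+$, with centre $Z$ and quotient $V_m=P_m/Z$.
\item $\pi$ is the projection $P_{m+1}\to C_p$, and $\Phi$ is the ideal generated by $y=\pi^*(x)$.
\item $\tau_a$ is translation by a point $a$ of $H$.
\item $\Theta=H(Q)=\Hom(\Lambda,C_p)$, where $\Lambda=\Zp^n$.
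\end{itemize}

\end{document}
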